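\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Superscars on polyhedral surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Averaging over Teichm\"uller deformations, we determine infinitely many eigenvalues and eigenfunctions of almost every translation surface of genus at least two, up to an error tending to zero. Every cylinder of closed geodesics turns out to carry eigenfunctions of the Friedrichs Laplacian that are asymptotic in $L^2$ to the Dirichlet modes of the cylinder, extended by zero. These are the superscars predicted by Bogomolny and Schmit. The same holds for the holomorphic extension, and a weaker statement holds for all self-adjoint extensions. The method also gives eigenfunctions with all their mass on bouncing ball orbits in almost every stretch of suitable polygons, stadia and Sinai billiards.

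\section{Introduction}

A polyhedral surface is flat outside finitely many vertices, and these points are what separates its spectral theory from that of a flat torus. At a fixed energy their influence is recorded by a finite matrix, the $S$-matrix. It compares the self-adjoint extensions of the symmetric Laplacian and their determinants \cite{HK}, and its value at zero is given by holomorphic invariants \cite{KL} (see \cite{Kalvin}, \cite{Liou} for recent related work). At high energy the vertices diffract waves, and much less is known.

We work mainly with polyhedral surfaces of trivial holonomy, that is, translation surfaces. On such a surface a density one subsequence of the eigenfunctions equidistributes in position \cite{MR}. Also, the mass of an eigenfunction in a fixed neighbourhood of the vertices is bounded from below \cite{HHM}. Neither result describes any individual eigenfunction.

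Kokotov and Lagota \cite{KL} ask how the spectral data of a polyhedron depend on the extension, the metric and the moduli. For individual eigenvalues and eigenfunctions there is a precise prediction, made by Bogomolny and Schmit \cite{BS} for pseudo-integrable billiards. Consider a maximal cylinder of closed geodesics, of circumference $L$ and height $w$. A wave running along it should be reflected by the vertices on its boundary as if by a Dirichlet wall. The Dirichlet modes of the cylinder should therefore be close to true eigenfunctions of the whole surface. These {\it superscars} have been seen numerically \cite{BS} and in microwave experiments \cite{Exp}. The bouncing ball modes of the stadium \cite{OH} are a similar phenomenon. We know two kinds of rigorous results in this direction. Friedland and Uebersch\"ar \cite{FU} constructed {\it quasimodes} localized in momentum. Hassell \cite{Hassell} proved that in almost every stadium some eigenfunctions put a {\it positive fraction} of their mass on the bouncing ball orbits, and the appendix to \cite{Hassell}, written with Hillairet, treats other partially rectangular domains.

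In the present paper we prove the prediction for almost every translation surface (Theorem \ref{main}). For every cylinder $Z$ and every $n\ge1$ there is a set of integers $m$, of upper density one, along which the Friedrichs Laplacian has a pair of eigenvalues, with normalized real eigenfunctions $u$, such that
\begin{equation}\label{intro}
\begin{gathered}
\lambda=\Big(\frac{2\pi m}{L}\Big)^2+\Big(\frac{\pi n}{w}\Big)^2+o(1),\\
u=\frac{2}{\sqrt{Lw}}\cos\Big(\frac{2\pi m x}{L}-\alpha\Big)\sin\frac{\pi n y}{w}\;{\bf 1}_Z+o_{L^2}(1).
\end{gathered}
\end{equation}
Here $x,y$ are the coordinates along and across $Z$, and the phase $\alpha$ depends on $u$. The mean spacing of the eigenvalues is constant, so (\ref{intro}) locates them to within a vanishing fraction of it. As a consequence, the exceptional subsequence in \cite{MR} cannot be removed, eigenfunctions can have all their momentum in any prescribed direction, and Zygmund's $L^4$ bound for the torus \cite{Zyg} fails almost surely in every higher genus. To our knowledge these statements are new. We do not obtain them for every surface, and we keep $n$ fixed as $m\to\infty$.

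In the first part of the paper we study the stretched Laplacians $-\partial_x^2-\sigma\partial_y^2$. The idea of moving the eigenvalues by a deformation is Hassell's. We add to it a device of Birman--Schwinger type: we fix the eigenvalue and regard $\sigma$ as the spectral parameter. The resulting eigenfunctions are orthogonal for a form that controls $\partial_y u$, so their whole span varies slowly across the cylinder. This gives both the Dirichlet wall and a bound of Wegner type \cite{Wegner} that excludes competing eigenvalues. No diffraction coefficient has to be computed. In the second part we apply this to translation surfaces, to other self-adjoint extensions, and to plane domains. An elementary local estimate is proved in the Appendix.

\section{Spectral averaging for stretched Laplacians}

\subsection{Stretching and bands}

Throughout this section $X$ is of one of the following two types.

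\smallskip
{\bf (S)} $X$ is a compact Riemann surface of genus at least two with the metric $|\omega|^2$, where $\omega\neq0$ is a holomorphic one-form. Its conical points form the zero set $\Sigma$ of $\omega$. On $X_0=X\setminus\Sigma$ we use local coordinates with $\omega=dx+i\,dy$, and we put $\cD=H^1(X)$. Up to a null set, $X$ is covered by finitely many open rectangles in $X_0$ with horizontal and vertical sides (near a conical point take squares with a corner there). We fix such a cover and call its members {\it pieces}.

\smallskip
{\bf (P)} $X=X_0$ is a bounded plane domain and $\cD=H^1_0(X)$. Up to finitely many horizontal segments, $X$ is a disjoint union of finitely many {\it pieces}
$$T=\{y_0<y<y_1,\ g_-(y)<x<g_+(y)\}$$
whose lateral sides lie in $\partial X$. The functions $g_\pm$ are continuous on $[y_0,y_1]$, and $g_-<g_+$ on $(y_0,y_1)$. Each of them is either constant, or $C^1$ with nowhere vanishing derivative on $(y_0,y_1)$. Every polygon is of this type. Functions from $\cD$ are extended by zero to $\R^2$.

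\smallskip
For a piece $T$ and an interval $S$ of heights, let $T_S=T\cap\{y\in S\}$. Let $Q_S\subset T_S$ be the largest rectangle of full height, which may be empty. In case (S) we have $Q_S=T_S$. In case (P) every vertical line meeting $T_S\setminus Q_S$ meets a lateral side of $T_S$. Hence
\begin{equation}\label{poinc}
\|u\|_{T_S\setminus Q_S}\le |S|\,\|u_y\|_{T_S},\qquad u\in\cD .
\end{equation}
Here and below $\|\cdot\|_U$ is the norm of $L^2(U,dx\,dy)$, and the subscript $X$ is omitted.

For $\sigma>0$ let $X_\sigma$ be $X$ with the metric $dx^2+\sigma^{-1}dy^2$. In case (S) this is, up to scale, the Teichm\"uller geodesic through $X$. The Friedrichs (respectively, Dirichlet) Laplacian of $X_\sigma$ is the operator $\Delta_\sigma=-\partial_x^2-\sigma\partial_y^2$ in $L^2(X,dx\,dy)$ with form domain $\cD$. Put
$$a(u,v)=\int_X u_x\bar v_x,\qquad b(u,v)=\int_X(u_y\bar v_y+u\bar v),\qquad \|u\|_b^2=b(u,u).$$
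Then $\Delta_\sigma+\sigma$ is generated by the form $a+\sigma b$. We fix an interval $I=[\sigma_-,\sigma_+]\subset(0,\infty)$. Constants $C,c$ may depend on $X$, $I$ and other fixed data, but not on the wave number $k$ or on the function being estimated.

A {\it band} of length $L$ and height $w$ is a maximal horizontal cylinder $(\R/L\Z)\times(0,w)$ in case (S), and a rectangular piece $(0,L)\times(0,w)$ in case (P). For $m,n\ge1$ its {\it waves} are the following functions, extended by zero:
\begin{align*}
\phi&=\sqrt{\frac2{Lw}}\;e^{\pm ikx}\sin\frac{\pi ny}{w},& k&=k_m=\frac{2\pi m}L &&\text{in case (S)},\\
\phi&=\frac2{\sqrt{Lw}}\,\sin kx\,\sin\frac{\pi ny}{w},& k&=k_m=\frac{\pi m}L &&\text{in case (P)}.
\end{align*}
We call $\mu=(\pi n/w)^2$ the {\it transverse eigenvalue} of $\phi$. The waves belong to $\cD$, and integration by parts gives, for $f\in\cD$,
\begin{equation}\label{wave}
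a(f,\phi)=k^2\langle f,\phi\rangle,\qquad b(f,\phi)=(1+\mu)\langle f,\phi\rangle+B_\phi(f),
\end{equation}
where
$$B_\phi(f)=\int_0^L\big[f\,\bar\phi_y\big]_{y=0}^{y=w}\,dx .$$
Since $\|\phi\|_b^2=1+\mu$, we have $|B_\phi(f)|\le C_\mu\|f\|_b$ uniformly in $m$.

\subsection{Eigenfunctions with a fixed eigenvalue}

By analytic perturbation theory (\cite{Kato}, Theorem VII.3.9 and Remark VII.4.22), $\Delta_\sigma+\sigma$ has an orthonormal eigenbasis $u_j(\sigma)$, with eigenvalues $E_j(\sigma)$, depending real-analytically on $\sigma>0$. For $E\in\R$ and a closed interval $J\subset I$, let $\cN(E,J)$ be the set of $j$ such that $E_j(t_j)=E$ for some $t_j\in J$. For such $j$ put
$$v_j=u_j(t_j)/\|u_j(t_j)\|_b .$$
Let $V(E,J)$ be the span of these functions, with the inner product $b$.

\begin{prop}\label{aver}
{\rm (i)} One has $E_j'=\|u_j\|_b^2\ge1$, so $t_j$ is unique. The $v_j$ form an orthonormal basis of $V(E,J)$.

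{\rm (ii)} For every Borel set $W\subset I\times\R$ and every bounded operator $G$ in $L^2(X)$,
\begin{equation}\label{av}
\int_I\ \sum_{j:\,(\sigma,E_j(\sigma))\in W}\|Gu_j(\sigma)\|^2\,d\sigma
=\int_\R\ \sum_{j\in\cN(E,I):\,(t_j,E)\in W}\|Gv_j\|^2\,dE .
\end{equation}

{\rm (iii)} $\dim V(E,J)\le C(|J|+o(1))E$ as $E\to\infty$, uniformly in $J$.
\end{prop}

{\bf Proof.} Subtracting the weak forms of two eigenvalue equations gives
$$(\sigma-\tau)\,b(u_i(\sigma),u_j(\tau))=(E_i(\sigma)-E_j(\tau))\,\langle u_i(\sigma),u_j(\tau)\rangle .$$
Thus $b(v_i,v_j)=0$ if $t_i\ne t_j$. If $E_i(\tau)=E_j(\tau)$, divide by $\sigma-\tau$ and let $\sigma\to\tau$. Since $u_i(\sigma)\to u_i(\tau)$ weakly in $\cD$, we get $b(u_i(\tau),u_j(\tau))=E_i'(\tau)\delta_{ij}$. This proves (i).

Formula (\ref{av}) is the substitution $E=E_j(\sigma)$, $dE=\|u_j\|_b^2\,d\sigma$, in each term.

For $J=[s,t]$ the dimension in (iii) equals $\#\{j:E_j(s)\le E\}-\#\{j:E_j(t)<E\}$. By Weyl's law, $E^{-1}\#\{j:E_j(\sigma)\le E\}\to|X|/(4\pi\sqrt\sigma)$. The convergence is uniform on $I$, because the functions are monotone in $\sigma$ and the limit is continuous. This gives (iii). $\square$

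\subsection{Slowly varying functions}

For $k\ge1$ let $\cS_k$ be the set of $u\in\cD$ for which there are $g_0,g_1\in L^2(X)$ with
\begin{equation}\label{slow}
u_{xx}+k^2u=g_0+\partial_yg_1\ \text{ in }X_0,\qquad \int_X\varrho\le1,
\end{equation}
where $\varrho=|u|^2+|u_y|^2+|g_0|^2+|g_1|^2$.

Let $u=\sum c_jv_j\in V(k^2+e,I)$ and $\tilde u=\sum t_jc_jv_j$. The eigenvalue equations give $u_{xx}+k^2u=\tilde u-eu-\tilde u_{yy}$. By orthogonality, $\|\tilde u\|_b\le\sigma_+\|u\|_b$. Therefore
\begin{equation}\label{ball}
\text{the unit ball of }V(k^2+e,I)\text{ is contained in }C(1+|e|)\,\cS_k .
\end{equation}
The following lemma is proved in the Appendix.

\begin{lem}\label{local} Let $u\in\cS_k$.

{\rm (a)} If $Q\subset X_0$ is a rectangle of length $\ell$ and height $d\le1$, then
$${\rm dist}_{L^2(Q)}\big(u,\ {\rm span}\{e^{ikx},e^{-ikx}\}\big)\le C\Big(d+\frac{\ell}{kd}\Big)\Big(\int_Q\varrho\Big)^{1/2}.$$

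{\rm (b)} Let $Z$ be a band and $\Lambda\ge1$. Let $\Pi$ be the spectral projection of $-\partial_x^2$ on $Z$ (periodic in case {\rm(S)}, Dirichlet in case {\rm(P)}) for the interval $(k^2-\Lambda,k^2+\Lambda)$. Then $\|u-\Pi u\|_Z\le C\Lambda^{-1/2}$.

{\rm (c)} Let $R=(0,\ell)\times S$ be a fixed rectangle, mapped to $X_0$ with bounded multiplicity by a map that is locally a translation. Pull $u$ back to $R$ and put $A_R^\pm(y)=\ell^{-1}\int_0^\ell u\,e^{\mp ikx}dx$. Then
$$\|A_R^\pm\|_{H^1(S)}\le C_R,\qquad \|u-A_R^+e^{ikx}-A_R^-e^{-ikx}\|_R\le C_Rk^{-1/2}.$$
\end{lem}

\begin{prop}\label{sing} Fix $K$ and let $|e|\le K$. Let $s_1\ge s_2\ge\dots$ be the singular values of the embedding $V(k^2+e,J)\to L^2(X)$. Then, for every $N_0\ge1$,
\begin{equation}\label{tail}
\sum_{N>N_0}s_N^2\le \frac C{N_0}+C\,(|J|+o(1))^{1/3}\qquad(k\to\infty),
\end{equation}
uniformly in $e$ and $J$. Moreover, for all large $k$,
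\begin{equation}\label{wegner}
\int_I\#\{j:|E_j(\sigma)-k^2|\le K\}\,d\sigma\le C .
\end{equation}
\end{prop}

{\bf Proof.} Let $p\ge1$. Cut each piece into $O(p)$ strips $T_S$ with $c/p\le|S|\le1/p$. Cut each $Q_S$ into $O(1+p^2/k)$ cells of length at most $k/p^2$. In all there are at most $C(p+p^3/k)$ cells.

Suppose $u\in V(k^2+e,J)$ is orthogonal to $e^{\pm ikx}$ on every cell. Then (\ref{ball}), Lemma \ref{local}(a) and (\ref{poinc}) give $\|u\|\le Cp^{-1}\|u\|_b$. By the min-max principle, $s_N\le C/p$ whenever $N>2C(p+p^3/k)$. Take $p=c\min\{N,(kN)^{1/3}\}$; if this is less than $1$, use $s_N\le1$ instead. We obtain
$$s_N^2\le C\big(N^{-2}+(kN)^{-2/3}\big).$$
Summing over $N_0<N\le C(|J|+o(1))k^2$, as allowed by Proposition \ref{aver}(iii), gives (\ref{tail}).

By (\ref{av}) with $G=1$, the left side of (\ref{wegner}) equals $\int_{-K}^K\sum_Ns_N^2\,de$ with $J=I$. This is bounded by (\ref{tail}). $\square$

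\subsection{Convergence of spectral projections}

Let $\cC$ be a finite family of bands of the same length $L$. We also write $\cC$ for their union.

\begin{defi} The family $\cC$ is exposed if each horizontal side of each of its bands contains an interval with the following property: a small rectangle attached to this interval from the outside is disjoint from $\cC$.

An infinite set $\cM$ of positive integers is screening for $\cC$ if
$$\sup_{u\in\cS_{k_m}}\|u\|_{X\setminus\cC}\to0\qquad\text{as } m\to\infty,\ m\in\cM .$$
\end{defi}

Let $\Pi_m$ be the orthogonal projection onto the closed span of all waves of $\cC$ with wave number $k_m$. Let $\Pi_{m,\mu}$ be the projection onto the span of those with transverse eigenvalue $\mu$. It has finite rank, independent of $m$. In what follows, a {\it fixed wave} means that the band, the number $n$ and the sign are fixed, while $m$ varies.

\begin{lem}\label{wall} Let $\cC$ be exposed and $\cM$ screening. As $m\to\infty$ in $\cM$, uniformly in $u\in\cS_{k_m}$, one has $\|u-\Pi_mu\|\to0$, and $B_\phi(u)\to0$ for each fixed wave $\phi$. The sum of $|\langle u,\phi\rangle|^2$ over the waves with $n>N$ is at most $C/N$.
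\end{lem}

{\bf Proof.} On a band $Z$ of $\cC$ we have $\Pi_mu=f_+(y)e^{ikx}+f_-(y)e^{-ikx}$, where $f_\pm$ are Fourier coefficients of $u$ in $x$ (with $f_-=-f_+$ in case (P)). They are bounded in $H^1(0,w)$, so their sine coefficients are $O(1/n)$. This gives the last assertion.

Lemma \ref{local}(b) with $\Lambda=ck$ gives $\|u-\Pi_mu\|_Z\le Ck^{-1/2}$. Together with screening, this gives the first assertion.

The trace of a function $f$ on a horizontal side of a fixed rectangle has squared $L^2$ norm at most $C\|f\|(\|f\|+\|f_y\|)$. Apply this to $u-\Pi_mu$ in $Z$, and to $u$ in the attached rectangle at the side $y=0$. Both traces tend to zero. Since $u\in H^1$, its traces from the two sides agree. Hence $f_+(0)e^{ikx}+f_-(0)e^{-ikx}\to0$ in $L^2$ of a fixed interval, and so $f_\pm(0)\to0$. In the same way $f_\pm(w)\to0$. Finally, $B_\phi(u)$ is a linear combination of these four numbers with coefficients independent of $m$. $\square$

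\smallskip
Let $P^\eps_{m,\mu}(\sigma)$ be the spectral projection of $\Delta_\sigma$ for the interval
$$[\,k_m^2+\sigma\mu-\eps,\ k_m^2+\sigma\mu+\eps\,].$$
The next proposition is the main step of the paper. We write $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm.

\begin{prop}\label{conv} Let $\cC$ be exposed, $\cM$ screening, and $\mu$ a transverse eigenvalue of $\cC$. For all small $\eps>0$,
$$\limsup_{m\to\infty,\ m\in\cM}\ \int_I\|P^\eps_{m,\mu}(\sigma)-\Pi_{m,\mu}\|^2_{HS}\,d\sigma\le C\eps^{1/3},$$
with $C$ independent of $\eps$.
\end{prop}

{\bf Proof.} Write $P=P^\eps_{m,\mu}(\sigma)$, $\Pi=\Pi_{m,\mu}$, $k=k_m$ and $\nu=1+\mu$. The range of $P$ is spanned by the $u_j(\sigma)$ with $|E_j(\sigma)-k^2-\sigma\nu|\le\eps$. We estimate the two terms in
$$\|P-\Pi\|_{HS}^2=\|(1-P)\Pi\|_{HS}^2+\|(1-\Pi)P\|_{HS}^2 .$$

Let $\phi$ be a fixed wave with transverse eigenvalue $\mu'$, and let $j\in\cN(k^2+e,I)$. Testing the equation for $v_j$ against $\phi$ and using (\ref{wave}), we get
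\begin{equation}\label{key}
\big(e-t_j(1+\mu')\big)\langle v_j,\phi\rangle=t_jB_\phi(v_j).
\end{equation}
Put $\kappa_\phi(m,e)=\sum_{j\in\cN(k^2+e,I)}|B_\phi(v_j)|^2$. The $v_j$ are $b$-orthonormal, so this is the squared norm of the functional $B_\phi$ on $V(k^2+e,I)$. It is therefore bounded uniformly in $m$ and $e\in\R$. By (\ref{ball}) and Lemma \ref{wall}, it tends to zero as $m\to\infty$ in $\cM$, uniformly for bounded $e$.

{\it The first term.} Let $\mu'=\mu$. Apply (\ref{av}) with $G$ the projection onto $\phi$, and then use (\ref{key}):
\begin{align*}
\int_I\|(1-P)\phi\|^2d\sigma&=\int_\R\ \sum_{j:\,|e-t_j\nu|>\eps}|\langle v_j,\phi\rangle|^2\,de\\
&\le\sigma_+^2\int_\R\frac{\kappa_\phi(m,e)\,de}{\max\{\eps,{\rm dist}(e,\nu I)\}^2}.
\end{align*}
This tends to zero by dominated convergence. Summing over the finitely many waves that span the range of $\Pi$ gives $\int_I\|(1-P)\Pi\|_{HS}^2\,d\sigma\to0$.

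{\it The second term.} Let $J_e=\{\sigma\in I:|e-\sigma\nu|\le\eps\}$. Then $|J_e|\le2\eps$, and $J_e$ is empty for $e$ outside a fixed bounded interval. Let $G_e$ be the operator $1-\Pi:V(k^2+e,J_e)\to L^2(X)$. By (\ref{av}),
\begin{equation}\label{second}
\int_I\|(1-\Pi)P\|_{HS}^2\,d\sigma=\int\|G_e\|_{HS}^2\,de .
\end{equation}

We claim that $\|G_e\|\to0$ uniformly in $e$. For a unit vector $u\in V(k^2+e,J_e)$,
$$\|G_eu\|^2=\|u-\Pi_mu\|^2+\sum_{\phi:\ \mu'\ne\mu}|\langle u,\phi\rangle|^2 .$$
By (\ref{ball}) and Lemma \ref{wall}, the first summand tends to zero, and the waves with $n>N$ contribute at most $C/N$. Now fix a wave with $\mu'\neq\mu$. For $t_j\in J_e$,
$$|e-t_j(1+\mu')|\ge\sigma_-|\mu-\mu'|-\eps\ge c>0$$
if $\eps$ is small, since the transverse eigenvalues form a discrete set. By (\ref{key}),
$$|\langle u,\phi\rangle|^2\le\sum_{j\in\cN(k^2+e,J_e)}|\langle v_j,\phi\rangle|^2\le C\kappa_\phi(m,e)\to0 .$$
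This proves the claim.

The $N$-th singular value of $G_e$ is at most $\min\{\|G_e\|,s_N\}$. Hence (\ref{tail}) gives
$$\|G_e\|_{HS}^2\le N_0\|G_e\|^2+C/N_0+C(2\eps+o(1))^{1/3}.$$
Insert this in (\ref{second}), let $m\to\infty$, and then let $N_0\to\infty$. $\square$

\begin{thm}\label{general} Let $\cC$ be an exposed family that has a screening set of density one. Then for almost every $\sigma>0$ and every transverse eigenvalue $\mu$ of $\cC$ there is a set of integers $m$, of upper density one, along which
$$\|P^{\eps_m}_{m,\mu}(\sigma)-\Pi_{m,\mu}\|_{HS}\to0\qquad\text{for some }\eps_m\to0 .$$
In particular, for large $m$ in this set, the number of eigenvalues of $\Delta_\sigma$ within $\eps_m$ of $k_m^2+\sigma\mu$ equals the rank of $\Pi_{m,\mu}$. Their normalized eigenfunctions satisfy $\|u-\Pi_{m,\mu}u\|\to0$.
\end{thm}

{\bf Proof.} Fix $\mu$ and put
$$\cE_m(\sigma)=\min\Big\{1,\ \inf_{\eps\in\Q,\ \eps>0}\big(\eps+\|P^\eps_{m,\mu}(\sigma)-\Pi_{m,\mu}\|_{HS}\big)\Big\}.$$
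By Proposition \ref{conv}, $\int_I\cE_m\,d\sigma\to0$ along a set of density one. By Fatou's lemma,
\begin{equation}\label{ces}
\liminf_{M\to\infty}\frac1M\sum_{m\le M}\cE_m(\sigma)=0
\end{equation}
for almost every $\sigma\in I$.

For such $\sigma$, choose $M_i\ge iM_{i-1}$ at which the mean in (\ref{ces}) is at most $4^{-i}$. Keep those $m\in(M_{i-1},M_i]$ for which $\cE_m(\sigma)\le2^{-i}$. There are at least $(1-i^{-1}-2^{-i})M_i$ of them, so we obtain the required set. Countably many $\mu$ and $I$ suffice. The last assertions hold because orthogonal projections at distance less than $1$ have equal rank. $\square$

\section{Superscars on translation surfaces and in plane domains}

\subsection{Screening on translation surfaces}

\begin{prop}\label{screenS} Let $X$ be of type {\rm(S)}, and let $\cC$ be a family of horizontal cylinders of circumference $L$. Assume that

{\rm (i)} every other horizontal cylinder has circumference incommensurable with $L$;

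{\rm (ii)} either the horizontal cylinders fill $X$ up to a null set, or every closed curve $\gamma$ with $\Im\int_\gamma\omega\ne0$ satisfies $\Re\int_\gamma\omega\notin L\Q$.

Then $\cC$ has a screening set of density one.
\end{prop}

{\bf Proof.} Let $R=(0,\ell)\times S$ be a piece. Each of its horizontal chords lies either inside $\cC$ or outside $\cC$. Let $Y\subset S$ be the set of heights of the latter. For $k=k_m$ put
$$\theta_m(y)=\sup_{u\in\cS_k}\big(|A_R^+(y)|+|A_R^-(y)|\big).$$
By Lemma \ref{local}(c), the functions $A_R^\pm$ are uniformly bounded and uniformly H\"older continuous with exponent $1/2$. The same lemma gives
\begin{equation}\label{out}
\sup_{u\in\cS_k}\|u\|^2_{R\setminus\cC}\le C\int_Y\theta_m(y)\,dy+Ck^{-1}.
\end{equation}

For almost every $y_*\in Y$, the horizontal leaf through the chord at height $y_*$ avoids $\Sigma$. By Poincar\'e recurrence we may also assume that it returns to $R$ at heights arbitrarily close to $y_*$. Fix such a $y_*$ and a small $\eta>0$. Choose a return, after time $\tau>0$, at a height $y_*+\delta$ with $|\delta|<\eta$.

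If the leaf is closed, take $\tau$ to be its length and $\delta=0$. Then $\tau/L$ is irrational by (i). If it is not closed, then $\delta\ne0$. Closing it up with a vertical segment gives a curve with period $\tau-i\delta$, so $\tau/L$ is irrational by (ii).

Let $R'=(0,\tau+\ell)\times S'$ be a thin rectangle along this part of the leaf, where $S'$ is a small interval around $y_*$. It passes through $R$ at its beginning and at its end. Apply Lemma \ref{local}(c) to $R'$, multiply by $e^{\mp ikx}$, and average over each of these two passages. In $L^2(S')$ we obtain
$$A^\pm_R(y)=A^\pm_{R'}(y)+O(k^{-1/2}),\qquad A^\pm_R(y+\delta)=e^{\pm ik\tau}A^\pm_{R'}(y)+O(k^{-1/2}).$$
So the function $e^{\pm ik\tau}A_R^\pm(y)-A_R^\pm(y+\delta)$ is $O(k^{-1/2})$ in $L^2(S')$. It is bounded in $H^1(S')$, and hence it is $O(k^{-1/4})$ at $y_*$. Therefore
$$|e^{2\pi im\tau/L}-1|\;\theta_m(y_*)\le C\eta^{1/2}+O(k^{-1/4}),$$
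where $C$ does not depend on $\eta$.

By equidistribution, the first factor is at least $\eta^{1/4}$ outside a set of $m$ of density $O(\eta^{1/4})$. So the Ces\`aro means of $\theta_m(y_*)$ have upper limit $O(\eta^{1/4})$. Since $\eta$ is arbitrary, they tend to zero.

By dominated convergence and (\ref{out}), summed over the pieces, the Ces\`aro means of $\sup_{u\in\cS_{k_m}}\|u\|^2_{X\setminus\cC}$ tend to zero. A bounded nonnegative sequence with this property tends to zero along a set of density one. $\square$

\subsection{Almost every translation surface}

Translation surfaces with prescribed conical angles form a stratum. The periods of $\omega$ on $H_1(X,\Sigma;\Z)$ are local coordinates on it, and ``almost every'' refers to Lebesgue (Masur--Veech) measure in these coordinates. The group $GL_2^+(\R)$ acts linearly on the periods. Call $X$ {\it generic} if any two classes in $H_1(X,\Sigma;\Z)$ whose periods are linearly dependent over $\R$ are themselves linearly dependent over $\Q$. This condition is $GL_2^+(\R)$-invariant. It fails only on countably many quadrics, hence on a null set.

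The following lemma belongs to the theory of homologous saddle connections \cite{EMZ}. We include a proof.

\begin{lem}\label{gen} On a generic surface all horizontal cylinders have the same circumference and form an exposed family. Their heights are pairwise incommensurable, and each of their boundary circles is a single saddle connection.
\end{lem}

{\bf Proof.} Every horizontal saddle connection and every core curve of a horizontal cylinder is crossed exactly once by some closed curve in $X_0$. For a saddle connection with distinct endpoints, take a small loop around one endpoint. In the remaining cases the curve is simple, closed and has nonzero period, so it does not separate $X$.

Thus all these curves, oriented in the direction of increasing $x$, give primitive classes in $H_1(X,\Sigma;\Z)$. By genericity they all give the same class $\gamma$, and so have the same length. In particular, each boundary circle of a cylinder is a single saddle connection.

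If this saddle connection had cylinders on both sides, the total angle at its endpoint would be $\pi+\pi$, which is impossible at a zero of $\omega$. There are finitely many horizontal saddle connections, so a small rectangle on its outer side meets no cylinder. Hence the family is exposed.

Suppose two distinct cylinders $Z,Z'$ have heights with $nw'=n'w$, where $n,n'\ge1$. Let $\beta,\beta'$ be the classes of segments crossing them upwards between conical points. Then $n\beta'-n'\beta$ has real period, so it is a rational multiple of $\gamma$. But its intersection number with the core of $Z$ is $\pm n'$, while that of $\gamma$ is zero. This is a contradiction. $\square$

\begin{thm}\label{main} In every stratum of genus at least two, almost every translation surface has the following property. Let $Z$ be any maximal cylinder, in any direction, of circumference $L$ and height $w$, and let $n\ge1$. Then there are a set of integers $m$ of upper density one and numbers $\eps_m\to0$ such that, for $m$ in this set, the Friedrichs Laplacian has exactly two eigenvalues, counted with multiplicity, within $\eps_m$ of
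$$(2\pi m/L)^2+(\pi n/w)^2 .$$
Their normalized real eigenfunctions satisfy {\rm(\ref{intro})}.
\end{thm}

{\bf Proof.} Let $X$ be generic. Fix a cylinder $Z$ and rotate $X$ so that $Z$ is horizontal. Let $\cC$ be the family of all horizontal cylinders. By Lemma \ref{gen}, it is exposed and satisfies condition (i) of Proposition \ref{screenS}.

The shear $(x,y)\mapsto(x+sy,y)$ preserves these properties, as well as the circumferences and heights. It replaces $\Re\int_\gamma\omega$ by $\Re\int_\gamma\omega+s\,\Im\int_\gamma\omega$. So condition (ii) holds on the sheared surface for all but countably many $s$.

For these $s$, Theorem \ref{general} applies with $\mu=(\pi n/w)^2$. The heights are incommensurable, so the range of $\Pi_{m,\mu}$ is spanned by the two waves of $Z$ with index $n$. After the stretch, $Z$ has height $w/\sqrt\sigma$, so $\sigma\mu$ is the value required in the statement. If $u$ is real then so is $\Pi_{m,\mu}u$, which gives the form (\ref{intro}).

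The assertion for a given cylinder and a given $n$ is expressed by (\ref{ces}), which is a Borel condition on the marked surface. We have shown that it holds for the image of $Z$ for almost every pair $(s,\sigma)$. It is invariant under rotations and dilations. Every $g\in GL_2^+(\R)$ is a shear followed by a stretch, a rotation and a dilation, so the assertion holds for the cylinder $gZ\subset gX$ for almost every $g$.

There are countably many pairs $(Z,n)$. Thus the Borel set $\mathcal B$ of surfaces violating the theorem has the property that $\{g:gX\in\mathcal B\}$ is a null set for every generic $X$. By Fubini's theorem, $g^{-1}\mathcal B$ is a null set for almost every $g$. The action preserves null sets, so $\mathcal B$ is a null set. $\square$

\smallskip
The approximation also holds for the gradients. Let $u$ be as in Theorem \ref{main}, with eigenvalue $\lambda$, and put $\phi=\Pi_{m,\mu}u$. Then $\langle u,\phi\rangle=\|\phi\|^2\to1$, and
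\begin{equation}\label{grad}
\|\nabla(u-\phi)\|^2=\lambda-2\lambda\|\phi\|^2+(k_m^2+\mu)\|\phi\|^2=o(\lambda).
\end{equation}

\begin{cor} On almost every translation surface of genus at least two the following hold.

{\rm (i)} For every cylinder $Z$ and every $n\ge1$, the density $\frac2{Lw}\sin^2(\pi ny/w){\bf 1}_Z$ is a weak limit of the densities $|u|^2$ of normalized eigenfunctions.

{\rm (ii)} For every direction $\theta$ there is a sequence of normalized eigenfunctions, with $\lambda\to\infty$, whose derivatives perpendicular to $\theta$ have norm $o(\sqrt\lambda)$.

{\rm (iii)} There is a sequence of $L^2$-normalized eigenfunctions that tends to zero in $L^1(X)$. Its norms in $L^p(X)$ tend to infinity for every $p>2$.
\end{cor}

{\bf Proof.} Statement (i) is immediate from (\ref{intro}).

For the direction of a cylinder, (ii) follows from (\ref{grad}). These directions are dense on every translation surface \cite{M86}, so a diagonal argument gives (ii) for all $\theta$.

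For (iii), fix $\eta>0$. Consider the surfaces having a cylinder that is bounded by single saddle connections and occupies less than the fraction $\eta$ of the area. They form an open $GL_2^+(\R)$-invariant set. It meets every component of every stratum: take a cylinder on a generic surface and decrease its height, noting that its complement has positive area by Lemma \ref{gen}. The action of $SL_2(\R)$ on the unit area surfaces of each component is ergodic \cite{M82}, \cite{V82}, so this set has full measure. Hence almost every surface has cylinders of arbitrarily small area. By (\ref{intro}), $\|u\|_{L^1}\le(Lw)^{1/2}+o(1)$. A diagonal argument and H\"older's inequality complete the proof. $\square$

\begin{Remark}{\rm Theorem \ref{main} covers almost every surface obtained from the pentagon construction discussed in \cite{KL}. Theorem \ref{general} also applies to some non-generic surfaces. The regular octagon with two horizontal sides of length $1$ splits into two horizontal cylinders, of circumferences $1+\sqrt2$ and $2+\sqrt2$. Their ratio is irrational and each is exposed. So both carry superscars for almost every $\sigma$.}
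\end{Remark}

\subsection{Other self-adjoint extensions}

Let $z=x+iy$, and let $D$ be the closure of $\partial_z$ on $C_0^\infty(X_0)$. The Friedrichs and the holomorphic extensions of the symmetric Laplacian are $\Delta_F=4D^*D$ and $\Delta_{hol}=4DD^*$ (see \cite{Hil} and \cite{KL}).

\begin{prop} Theorem \ref{main} holds for $\Delta_{hol}$ as well, with the main term in {\rm(\ref{intro})} replaced by a linear combination of the two waves of $Z$.
\end{prop}

{\bf Proof.} For $\lambda>0$, the map $u\mapsto2\lambda^{-1/2}Du$ takes the $\lambda$-eigenspace of $\Delta_F$ unitarily onto that of $\Delta_{hol}$. By (\ref{grad}), $2\lambda^{-1/2}Du=k_m^{-1}\phi_x+o_{L^2}(1)$. The function $\phi_x$ lies in the range of $\Pi_{m,\mu}$. $\square$

\smallskip
For an arbitrary extension we obtain a positive fraction of the mass, as in \cite{Hassell}. No assumption on the surface or the cylinder is needed.

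\begin{prop} Let $Z$ be a horizontal cylinder on any translation surface $X$ of genus at least two. Let $\psi_m=e^{ik_mx}\chi(y)$, where $\chi\in C_0^\infty(0,w)$ and $\|\psi_m\|=1$. For almost every $\sigma$ there are $c>0$ and infinitely many $m$ with the following property. Every self-adjoint extension of the symmetric Laplacian on $X_\sigma$ has a normalized eigenfunction $u$, with eigenvalue $k_m^2+O(1)$, such that $|\langle u,\psi_m\rangle|\ge c$.
\end{prop}

{\bf Proof.} Let $\tilde\Delta$ be such an extension. Since $\psi_m\in C_0^\infty(X_0)$, there is $K$ with $\|(\tilde\Delta-k_m^2)\psi_m\|\le K/2$ for all $m$ and all $\sigma\in I$. So at least $3/4$ of the spectral mass of $\psi_m$ lies in $[k_m^2-K,k_m^2+K]$.

By (\ref{wegner}), applied with $K+\sigma_+$, and Fatou's lemma, for almost every $\sigma$ the operator $\Delta_\sigma$ has a bounded number of eigenvalues in this interval along a sequence of $m$. The symmetric Laplacian has finite deficiency indices $(q,q)$. Hence $\tilde\Delta$ has discrete spectrum and at most $q$ more eigenvalues in the interval. One of the corresponding eigenfunctions carries a fixed fraction of the mass of $\psi_m$. $\square$

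\subsection{Plane domains}

\begin{thm}\label{plane} Let $X$ be of type {\rm(P)}, and let $\cC$ be an exposed family of bands of length $L$. Assume that the lengths of all other bands are incommensurable with $L$. Then the conclusion of Theorem \ref{general} holds.

In particular, let $\cC$ be a single rectangle $Z=(0,L)\times(0,w)$. Then for almost every $\sigma$ and every $n\ge1$, along a set of $m$ of upper density one, $\Delta_\sigma$ has simple eigenvalues $(\pi m/L)^2+\sigma(\pi n/w)^2+o(1)$ with eigenfunctions
$$u=\frac2{\sqrt{Lw}}\,\sin\frac{\pi mx}L\,\sin\frac{\pi ny}w\;{\bf 1}_Z+o_{L^2}(1).$$
\end{thm}

{\bf Proof.} We must find a screening set of density one. Let $u\in\cS_k$ with $k=k_m$.

First consider a band $Z'$ of length $L'$ with $L'/L\notin\Q$. By equidistribution, ${\rm dist}(mL'/L,\Z)\ge m^{-1/2}$ on a set of $m$ of density one. For these $m$, the distance from $k^2$ to the Dirichlet spectrum of $(0,L')$ is at least $cm^{1/2}$. Lemma \ref{local}(b) with $\Lambda=cm^{1/2}$ and $\Pi=0$ gives $\|u\|_{Z'}\le Cm^{-1/4}$.

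Now let $T$ be a piece that is not a rectangle, say with $g_+$ not constant. Fix a compact interval $Y\subset(y_0,y_1)$. On a neighbourhood of $Y$ we have $|g_+'|\ge c$ and $g_+-g_-\ge c$. Cut $Y$ into intervals $S$ of length $d\asymp k^{-1/2}$, and let $3S$ be the concentric interval of length $3d$.

Let $Q'$ be the part of $Q_S$ of width $cd$ adjacent to its right side. Since $\inf_{3S}g_+\le\inf_Sg_+-cd$, the rectangle $Q'$ is disjoint from $Q_{3S}$. So (\ref{poinc}) gives $\|u\|_{Q'}\le3d\,\|u_y\|_{T_{3S}}$.

By Lemma \ref{local}(a) there is $h=\alpha e^{ikx}+\beta e^{-ikx}$ with $\|u-h\|^2_{Q_S}\le Cd^2\int_{Q_S}\varrho$. Since $kd\to\infty$, we have $\|h\|_{Q_S}^2\le Cd^{-1}\|h\|^2_{Q'}$ for large $k$. Combining these bounds with (\ref{poinc}) for $S$, we get
$$\|u\|^2_{T_S}\le Cd\int_{T_{3S}}\varrho .$$
Summing over $S$ gives $\|u\|^2_{T_Y}\le C_Yk^{-1/2}$.

Finally, $\int|u(x,y)|^2dx\le2\|u\|\,\|u_y\|\le1$ for every $y$. So the rest of $T$ contributes at most $|(y_0,y_1)\setminus Y|$, which can be made arbitrarily small. Hence $\sup_{u\in\cS_k}\|u\|_T\to0$. There are finitely many pieces, and the proof is complete. $\square$

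\begin{Remark}{\rm Theorem \ref{plane} applies to an L-shaped polygon whose two horizontal strips have incommensurable lengths. It applies to any trapezoid, with arbitrary angles, whose two vertical sides are joined by an interval of horizontal chords. Odd reflection then gives superscars on the doubles of these polygons, which are polyhedral surfaces of nontrivial holonomy.

It also applies to a rectangle with an axis-parallel elliptical obstacle in its interior. This billiard is ergodic for every $\sigma$ \cite{Sinai}. For almost every $\sigma$ it thus has eigenfunctions whose entire mass concentrates on the bouncing ball orbits, a null set in phase space. Stadia with half-elliptical caps are covered in the same way. The stadium with circular caps corresponds to a single value of $\sigma$ and is not covered.}
\end{Remark}

\section{Appendix}

Here we prove Lemma \ref{local}.

\smallskip
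{\bf Step 1. Reduction to an ordinary differential equation.} Let $Q=(0,\ell)\times(0,d)$ with $d\le1$, and let (\ref{slow}) hold in $Q$. Fix $\psi_0\in C_0^\infty(0,1)$ with $\psi_0\ge0$ and $\int\psi_0=1$. Put $\psi(y)=d^{-1}\psi_0(y/d)$ and $h(x)=\int u(x,y)\psi(y)\,dy$. We have $|u(x,y)-h(x)|\le\int_0^d|u_y(x,t)|\,dt$, and hence
\begin{equation}\label{A1}
\|u-h\|_Q\le d\,\|u_y\|_Q .
\end{equation}
Testing (\ref{slow}) against $\psi$ gives $h''+k^2h=r$, where $r=\int(g_0\psi-g_1\psi')\,dy$. In particular $h\in H^2(0,\ell)$. The $L^2$ norms of $\psi$ and $\psi'$ are $Cd^{-1/2}$ and $Cd^{-3/2}$. Regarding $r$ as a function on $Q$, we therefore have
\begin{equation}\label{A2}
\|r\|_Q\le Cd^{-1}\Big(\int_Q\varrho\Big)^{1/2}.
\end{equation}

{\bf Step 2. Rectangles.} The function $h$ differs from a linear combination of $e^{\pm ikx}$ by $k^{-1}\int_0^x\sin k(x-t)\,r(t)\,dt$. The norm of this difference in $L^2(Q)$ is at most $\ell k^{-1}\|r\|_Q$. Together with (\ref{A1}) and (\ref{A2}), this proves (a).

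\smallskip
{\bf Step 3. Bands.} Cut the band into strips $Q$ of full length and of height $d\asymp\Lambda^{-1/2}$, $d\le1$. On each strip, $h$ is periodic in case (S) and vanishes at both ends in case (P). So $h$ lies in the domain of $-\partial_x^2$, and $\|(1-\Pi)h\|_Q\le\Lambda^{-1}\|r\|_Q$. Since $\Pi$ acts only in $x$, (\ref{A1}) and (\ref{A2}) give
$$\|(1-\Pi)u\|_Q\le C\Big(d+\frac1{\Lambda d}\Big)\Big(\int_Q\varrho\Big)^{1/2}.$$
Summing the squares over the strips proves (b).

\smallskip
{\bf Step 4. Amplitudes.} The bound on $\|A_R^\pm\|_{H^1(S)}$ follows from the Cauchy--Schwarz inequality. For the second bound in (c) we may assume that $k$ is large. Apply Step 2 to the pull-back of $u$ on strips of $R$ of height $d\asymp k^{-1/2}$. This gives step functions $\alpha,\beta$ with
$$\|u-\alpha(y)e^{ikx}-\beta(y)e^{-ikx}\|_R\le C_Rk^{-1/2}.$$
Since $|\int_0^\ell e^{2ikx}dx|\le1/k$, the functions $\alpha,\beta$ are bounded in $L^2(S)$. Multiplying by $e^{\mp ikx}$ and averaging in $x$ shows that $A_R^+-\alpha$ and $A_R^--\beta$ are $O(k^{-1/2})$ in $L^2(S)$. This proves (c). $\square$

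\begin{thebibliography}{99}

\bibitem{Exp} E. Bogomolny, B. Dietz, T. Friedrich, M. Miski-Oglu, A. Richter, F. Sch\"afer, C. Schmit, First experimental observation of superscars in a pseudointegrable barrier billiard, Phys. Rev. Lett. 97 (2006), 254102.

\bibitem{BS} E. Bogomolny, C. Schmit, Structure of wave functions of pseudointegrable billiards, Phys. Rev. Lett. 92 (2004), 244102.

\bibitem{EMZ} A. Eskin, H. Masur, A. Zorich, Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants, Publ. Math. IH\'ES 97 (2003), 61--179.

\bibitem{FU} O. Friedland, H. Uebersch\"ar, Superscarred quasimodes on flat surfaces with conical singularities, preprint, 2018.

\bibitem{Hassell} A. Hassell, Ergodic billiards that are not quantum unique ergodic (with an appendix by A. Hassell and L. Hillairet), Ann. of Math. 171 (2010), 605--618.

\bibitem{HHM} A. Hassell, L. Hillairet, J. Marzuola, Eigenfunction concentration for polygonal billiards, Comm. Partial Differential Equations 34 (2009), 475--485.

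\bibitem{Hil} L. Hillairet, Spectral theory of translation surfaces: a short introduction, S\'emin. Th\'eor. Spectr. G\'eom. 28 (2009--2010), 51--62.

\bibitem{HK} L. Hillairet, A. Kokotov, Krein formula and $S$-matrix for Euclidean surfaces with conical singularities, J. Geom. Anal. 23 (2013), 1498--1529.

\bibitem{Kalvin} V. Kalvin, Determinants of Dirichlet and Neumann Laplacians on constant curvature surfaces with geodesic polygonal boundary, arXiv:2610.35383.

\bibitem{Kato} T. Kato, Perturbation theory for linear operators, 2nd ed., Springer, 1976.

\bibitem{KL} A. Kokotov, K. Lagota, Green function and self-adjoint Laplacians on polyhedral surfaces, Canad. J. Math. 72 (2020), 1324--1351.

\bibitem{Liou} J.-M. Liou, Weyl curves and zeta determinants of conic Laplacians on Riemann surfaces, arXiv:2606.20818.

\bibitem{MR} J. Marklof, Z. Rudnick, Almost all eigenfunctions of a rational polygon are uniformly distributed, J. Spectr. Theory 2 (2012), 107--113.

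\bibitem{M82} H. Masur, Interval exchange transformations and measured foliations, Ann. of Math. 115 (1982), 169--200.

\bibitem{M86} H. Masur, Closed trajectories for quadratic differentials with an application to billiards, Duke Math. J. 53 (1986), 307--314.

\bibitem{OH} P. W. O'Connor, E. J. Heller, Quantum localization for a strongly classically chaotic system, Phys. Rev. Lett. 61 (1988), 2288--2291.

\bibitem{Sinai} Ya. G. Sinai, Dynamical systems with elastic reflections, Russian Math. Surveys 25 (1970), 137--189.

\bibitem{V82} W. A. Veech, Gauss measures for transformations on the space of interval exchange maps, Ann. of Math. 115 (1982), 201--242.

\bibitem{Wegner} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981), 9--15.

\bibitem{Zyg} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, Studia Math. 50 (1974), 189--201.

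\end{thebibliography}

\end{document}
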